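\documentclass[10pt,journal,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[inline]{enumitem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\Test}{Test}
\DeclareMathOperator{\id}{id}
\newcommand{\SVA}{\mathcal{SVA}}

\begin{document}
\title{Byzantine Agreement on Unknown Expanders:\\ Linearly Many Faults in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Byzantine agreement in a bounded-degree network of $n$ nodes in which no node knows the topology. Earlier protocols for this setting tolerate $o(n/\log n)$ faulty nodes. We introduce Saturated View Agreement ($\SVA$), a deterministic polynomial-time protocol that tolerates $t\le\varepsilon n$ faulty nodes on every bounded-degree expander, for a constant $\varepsilon>0$. All but $O(t)$ nodes reach exact agreement. A node needs only its own identifier and bounds on the identifiers, the degree, and the expansion. Faulty nodes may forge any number of identities. If the topology is known, the same method lets all but $O(t)$ nodes communicate reliably in $O(\log n)$ rounds with polynomial computation. Upfal's protocol for expanders needs exponential computation for this task. The main tools are a semidefinite program that caps the support any report can give to others, and a saturated averaging test that validates its solutions.
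\end{abstract}

\section{Introduction}

This paper concerns Byzantine agreement~\cite{LSP} in sparse networks. Each node starts with a bit and talks only to its neighbors, while an attacker controls some of the nodes. When degrees are bounded, the attacker can surround honest nodes and cut them off. The goal is therefore \emph{almost-everywhere} agreement~\cite{DPPU}, in which a small set of honest nodes is excused. We ask two questions:
\begin{enumerate*}
\item Can nodes that do not know the topology agree when a constant fraction of them is faulty?
\item Can they do so in polynomial time on every expander, rather than on a network designed for the purpose?
\end{enumerate*}
We answer both affirmatively with the Saturated View Agreement ($\SVA$) protocol.

\subsection{Related Work}

Dwork, Peleg, Pippenger, and Upfal~\cite{DPPU} introduced almost-everywhere agreement and gave bounded-degree networks that tolerate $O(n/\log n)$ faults. Upfal~\cite{Upfal} reached a linear number of faults on strong expanders, but his nodes search over fault sets and use exponential time. Efficient protocols for linearly many faults were later found for specially built networks of logarithmic or polylogarithmic degree~\cite{KSSV,CGO,JRV}. Bafna and Minzer~\cite{BM} obtained constant degree and polylogarithmic work with a construction based on high-dimensional expanders. In all of these protocols, the nodes know the topology.

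For unknown expanders, the protocol of~\cite{APR} tolerates $\sqrt n/\operatorname{polylog} n$ faults. The closest earlier result is that of Augustine, Dufoulon, and Pandurangan~\cite{ADP}. Their randomized protocol tolerates $o(n/\log n)$ faults in $\widetilde O(n^2)$ rounds. It samples nodes by random walks and limits the number of walks that may cross a link. A walk needs order $\log n$ steps to mix, and so the method requires a fault fraction below $1/\log n$. To our knowledge, it has remained open whether linearly many faults can be tolerated without knowledge of the topology, even with unbounded computation.

A separate line of work treats real-valued estimation and approximate consensus by trimming or clipping~\cite{LeBlanc,CKM,GDH}. One example is the saturated innovation update of Chen, Kar, and Moura~\cite{CKM}, which estimates a parameter when a minority of sensors is attacked. Their algorithm caps each innovation at a level that honest sensors provably never exceed. The attack then has bounded influence, and a deterministic recursion driven by the spectral gap bounds the error. In~\cite{CKM} all agents follow the protocol and all messages are correct, so Byzantine agreement does not arise.

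\subsection{Summary of Contributions}

We show that $\SVA$ raises the number of tolerable faults on unknown expanders from $o(n/\log n)$ to $\Theta(n)$. The protocol is deterministic and runs in polynomial time. The polynomial is much larger than that of~\cite{ADP}.

The obstacle is that, with $\varepsilon n$ faults, almost every walk of length $\log n$ may meet a faulty node. Almost all the reports that a node receives from far away may then be forged. We get around this in two steps, which loosely resemble the saturation in~\cite{CKM}. First, a node looks for a set of reports that support each other, subject to a cap on how much support one report can give. The honest reports never exceed the cap, and expansion forces any solution to expose a good approximation of them. Second, the node checks each candidate with a saturated averaging recursion, whose error obeys a deterministic geometric bound. Together these steps let a node read most of the honest nodes' messages. We then turn this into a permanent channel from some honest node, which suffices for agreement.

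Several components come from elsewhere. Views are standard in anonymous networks~\cite{YK}. The pruned core follows~\cite{Upfal}. The analysis of our semidefinite program is modeled on that of unique games on expanders~\cite{AKKSTV}. The saturated test is a real-valued relative of majority decoding on expanders~\cite{SS}. The outer loop is the phase-king method~\cite{BGP}.

Section~\ref{sec:background} gives the model, and Section~\ref{sec:alg} describes $\SVA$. Section~\ref{sec:main} states the results, and Section~\ref{sec:analysis} proves them from three lemmas that are established in the appendix. Section~\ref{sec:example} gives an example, and Section~\ref{sec:conclusion} concludes.

\textit{Notation}: We write $[m]=\{1,\dots,m\}$. For a function $y$ on a set $V$ of $n$ nodes, $\bar y=\frac1n\sum_w y(w)$ and $\|y\|^2=\frac1n\sum_w y(w)^2$. We write $a_+=\max(a,0)$, and $X\succeq0$ means that $X$ is symmetric and positive semidefinite. The Laplacian of the network is $L$, and $\lambda_2(L)$ is its second smallest eigenvalue.

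\section{Background}\label{sec:background}

\subsection{Network and Communication Model}

The network is a simple undirected graph $G=(V,E)$ with $n$ nodes that operate in synchronous rounds. Each node numbers its links, and we call these numbers \emph{ports}. A node sees the port on which a message arrives. It does not know who is at the other end.

\begin{assumption}\label{a:graph}
Every degree is at most $\Delta$, and $\lambda_2(L)\ge g>0$, where $\Delta$ and $g$ are constants.
\end{assumption}
\noindent By Cheeger's inequality, this covers every family of bounded-degree expanders. The graph need not be regular.

\begin{assumption}\label{a:ids}
The nodes have distinct identifiers $\id(w)\in[N]$, where $N\ge2$. Each node knows its own identifier, its own ports, and the numbers $N$, $\Delta$, and $g$.
\end{assumption}
\noindent The nodes know neither $n$ nor which identifiers are in use. We measure complexity in terms of $N$, so it is polynomial in $n$ under the usual convention $N=n^{O(1)}$. Implied constants depend only on $\Delta$, $g$, and the accuracy parameter $\sigma$ introduced below.

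\subsection{Attacker Model}

The attacker controls a set $B$ of $t$ \emph{faulty} nodes. All other nodes are \emph{honest}. The attacker knows the graph and all states and messages, and it has unlimited computing power. Faulty nodes may send different messages on different links, impersonate other nodes, and invent nodes. There is no cryptography.

\begin{assumption}\label{a:faults}
$t\le\varepsilon n$, where $\varepsilon$ is the constant in~\eqref{eq:params}.
\end{assumption}
\noindent Since our protocol is deterministic, an adaptive attacker is covered by letting $B$ contain every node that is ever corrupted. A corrupted link is covered by placing one of its endpoints in $B$.

\section{Saturated View Agreement ($\SVA$) Algorithm}\label{sec:alg}

The parameters are chosen as follows.
\begin{enumerate}
\item Choose an accuracy $\sigma\in(0,10^{-3}]$, taken to be rational.
\item Let $c\ge1$ be the least integer with $(1-\frac{g}{2\Delta})^c\le\sigma^2$.
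\item Set $d=(2\Delta)^c$ and
\begin{equation}\label{eq:params}
R=\lceil\log_2N\rceil,\quad \tau=\frac{\sigma}{4N},\quad \varepsilon=\frac{\sigma^2}{32(c+1)}.
\end{equation}
\end{enumerate}

Each node adds loops to itself until it has exactly $2\Delta$ ports. A sequence $p$ of ports then defines a walk from any node $w$, whose endpoint we denote by $w\cdot p$. The walk is \emph{clean} if all its nodes, including both ends, are honest. A \emph{hop} is a sequence of $c$ ports. The set $J=[2\Delta]^c$ of hops has $d$ elements.

The transition matrix of a random hop is $P=(I-\frac{L}{2\Delta})^c$, that is, $(Py)(w)=\frac1d\sum_{j\in J}y(w\cdot j)$. The eigenvalues of $L$ lie in $[0,2\Delta]$, so
\begin{equation}\label{eq:mix}
P=\tfrac1n\mathbf 1\mathbf 1^T+Q,\qquad \|Q\|_{\rm op}\le\sigma^2 .
\end{equation}

The protocol is built from five subroutines.

\underline{Exchange}: Each node $w$ holds a string $\mu_w$ of an agreed length and sets $Z_0(w)=\mu_w$. In round $\ell+1$, it sends $Z_\ell(w)$ on every port. It then forms $Z_{\ell+1}(w)$ from $\mu_w$ and the $2\Delta$ messages received. Here and below, missing or malformed data are replaced by a default of the correct format. The exchange lasts $cR$ rounds.

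The \emph{view} $Z_\ell(w)$ is a complete $2\Delta$-ary tree of depth $\ell$ with a string at each vertex. For such a tree $z$, let $\head(z)$ be the string at its root, and let $z[p]$ be the subtree at position $p$. Write $z_k(w)=Z_{ck}(w)$. By induction on the length of the walk,
\begin{equation}\label{eq:view}
z_k(w)[p]=z_{k-i}(w\cdot p)
\end{equation}
whenever $p\in J^i$, $i\le k$, and the walk $p$ from $w$ is clean.

\underline{Saturated Test}: Let $\sat(a)=\max(-\sigma,\min(\sigma,a))$. For a level $\theta$, define
\begin{equation}
\psi_\theta(a)=\frac12+\frac{\sat(a-\theta)}{2\sigma}.
\end{equation}
Given $x:J^R\to[0,1]$, extend it to shorter sequences of hops by
\begin{equation}\label{eq:test}
x(p)=\psi_\theta\Big(\frac1d\sum_{j\in J}x(pj)\Big).
\end{equation}
Set $\Test_\theta(x)=1$ if $x(\emptyset)>\frac12$, and $\Test_\theta(x)=0$ otherwise. This is a local computation.

\underline{Collect}: Each node $w$ holds a string $\mu_w$ that begins with $\id(w)$. The nodes run Exchange. Node $v$ then forms the sets
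\begin{equation}
U_k=\{z_R(v)[p]:p\in J^{R-k}\},\qquad 0\le k\le R,
\end{equation}
in which identical subtrees are merged into one element. The only element of $U_R$ is $r=z_R(v)$. If $z\in U_{k+1}$ and $j\in J$, then $z[j]\in U_k$.

For each cap $m\in[N]$, node $v$ searches for a matrix $X\succeq0$, indexed by the disjoint union $U$ of the sets $U_k$, such that
\begin{equation}\label{eq:s1}
X_{rr}\ge\tfrac12,\qquad 0\le X_{zz'}\le X_{zz}\le1\quad(z,z'\in U),
\end{equation}
and such that, for all $k<R$ and $z\in U_{k+1}$,
\begin{align}
\frac1d\sum_{j\in J}X_{z,z[j]}&\ge(1-\sigma)X_{zz}-\tau,\label{eq:s2}\\
\sum_{z'\in U_k}X_{zz'}&\le m\,(X_{zz}+\tau).\label{eq:s3}
\end{align}
The search uses the ellipsoid method, as specified in the appendix. One may read $X_{zz'}$ as the extent to which both $z$ and $z'$ are believed. Constraint~\eqref{eq:s2} says that believing a view entails believing most of its children. Constraint~\eqref{eq:s3} is the cap.

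Each solution found and each $z\in U_{k+1}$ give a \emph{candidate}, which is the following weight function on strings:
\begin{equation}\label{eq:cand}
y(\mu)=\min\Big\{1,\sum_{z'\in U_k:\,\head(z')=\mu}\frac{X_{zz'}}{X_{zz}+\tau}\Big\}.
\end{equation}
The candidate is \emph{accepted} if $\Test_{1-6\sigma}(x)=1$ for the leaf values $x(p)=y(\head(r[p]))$, $p\in J^R$. Node $v$ takes an accepted candidate of least total weight $\sum_\mu y(\mu)$ and outputs the list
\[
A_v=\{\mu:y(\mu)>\tfrac12\}.
\]
If no candidate is accepted, the list is empty. If exactly one string in $A_v$ begins with the identifier $i$, we call that string the \emph{entry} of $v$ for $i$.

\underline{Setup}: Each node sends the number of each port over that port. Node $w$ thereby records, for each of its ports $i$, the port $\rho_w(i)$ at the other end, with $\rho_w(i)=i$ for a loop. The nodes run Exchange on the strings $(\id(w),\rho_w)$.

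For each $p=(i_1,\dots,i_\ell)\in J^R$, where $\ell=cR$, node $u$ reads from its view the strings $(\id_s,\rho_s)$, $0\le s\le\ell$, that lie along $p$. It sets
\[
\kappa_u(p)=\big(\id_\ell,\ (\rho_{\ell-1}(i_\ell),\dots,\rho_0(i_1))\big).
\]
We call the table $\kappa_u$ the \emph{key} of $u$. If $p$ is clean from $u$, then $\kappa_u(p)$ consists of the identifier of $u\cdot p$ and the port sequence that retraces the walk back to $u$.

Finally, the nodes run Collect on the strings $(\id(w),\kappa_w)$. Each node stores the keys in its entries and never changes them.

\underline{Relay}: Each node $w$ holds a bit $\beta_w$. The nodes run Exchange on these bits, and $w$ obtains the table $Y_w(q)=\head(z_R(w)[q])$, $q\in J^R$. They then run Collect on the strings $(\id(w),Y_w)$.

Node $v$ \emph{decodes with a key} $\kappa$ as follows. For $p\in J^R$, let $(i,q)=\kappa(p)$. Set $x(p)=Y(q)$ if $v$ has an entry $(i,Y)$, and set $x(p)=0$ otherwise. The decoded bit is $\Test_{1/2}(x)$.

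\underline{Agreement}: Each node $v$ initializes $b_v$ to its input, and the nodes run Setup once. They then perform phases $i=1,\dots,N+1$, each with three steps.
\begin{enumerate}
\item The nodes run Exchange on the bits $b_w$. Node $v$ computes $h_v(\theta)=\Test_\theta(x)$ for $\theta\in\{\frac14,\frac12,\frac34\}$, where $x(p)=\head(z_R(v)[p])$. For this phase, $v$ is \emph{locked on $1$} if $h_v(\frac34)=1$. Otherwise, it is \emph{locked on $0$} if $h_v(\frac14)=0$.
\item The nodes run Relay with $\beta_w=h_w(\frac12)$.
\item A locked node sets $b_v$ to the bit on which it is locked. Any other node sets $b_v$ to the bit it decodes with its stored key for identifier $i$, or to $0$ if it has no such key.
\end{enumerate}
After the last phase, $v$ outputs $b_v$.

\section{Main Results}\label{sec:main}

Throughout, Assumptions~\ref{a:graph}--\ref{a:faults} are in force.

\begin{theorem}[Resilience of $\SVA$]\label{thm:main}
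There is a set $K$ of honest nodes, depending only on $G$, $B$, and the parameters, with
\[
|K|\ge n-\frac{4(c+1)}{\sigma}\,t,
\]
such that the following hold for all inputs and every attacker strategy.
\begin{enumerate}
\item All nodes in $K$ output the same bit.
\item If at least $9n/10$ honest nodes have input $b$, then that bit is $b$. In particular, this holds if all honest nodes have input $b$.
\end{enumerate}
The protocol takes $O(N\log N)$ rounds. Each honest node sends $N^{O(1)}$ bits and performs $N^{O(1)}$ bit operations.
\end{theorem}

One may fix $\sigma=10^{-3}$ in Theorem~\ref{thm:main}. Messages have lengths known in advance, so they can be split. The protocol therefore also runs in $N^{O(1)}$ rounds with $O(\log N)$ bits per link per round.

The main step toward Theorem~\ref{thm:main} is the following result, which holds for the same set $K$.

\begin{theorem}[Collection]\label{thm:collect}
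Collect takes $O(\log N)$ rounds and time polynomial in $N$ and the string length. For every $v\in K$, the list $A_v$ omits at most $18\sigma n$ of the strings $\{\mu_w:w\in K\}$ and contains at most $18\sigma n$ other strings.
\end{theorem}

Thus the attacker can get only a small fraction of its forged identities accepted, however many it creates. Also, $|A_v|$ estimates the unknown size $n$ to within $19\sigma n$.

\begin{theorem}[Known topology]\label{thm:known}
Suppose the nodes also know $G$, with its identifiers and ports. Then every node in $K$ can deliver a bit correctly to every node in $K$, all at the same time, in $O(\log N)$ rounds with $N^{O(1)}$ computation.
\end{theorem}

With known topology one can take $N=n$. Theorem~\ref{thm:known} then gives the guarantee of~\cite{Upfal}, with a smaller constant $\varepsilon$, and replaces its exponential computation by polynomial computation. It uses more work than~\cite{BM}, but it applies to every bounded-degree expander.

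\section{Analysis of $\SVA$: Proofs of the Theorems}\label{sec:analysis}

We need three lemmas, which are proved in the appendix. Given a set $K$ and $w\in K$, call a hop $j$ \emph{good for $w$} if its walk from $w$ is clean and ends in $K$. A sequence of hops from $u\in K$ is \emph{good} if each hop is good for the node at which it starts. Good sequences are clean.

\begin{lemma}[Core]\label{lem:core}
There is a set $K$ of honest nodes with
\[
n-|K|\le4(c+1)t/\sigma\le\sigma n/8
\]
such that, for every $w\in K$, at least $(1-\sigma)d$ hops are good for $w$.
\end{lemma}

We fix this set $K$ from now on.

\begin{lemma}[Saturated test]\label{lem:test}
Let $u\in K$, $\theta\in[3\sigma,1-3\sigma]$, $x:J^R\to[0,1]$, and $y:V\to[0,1]$.
\begin{enumerate}
\item[(a)] If $x(p)\ge y(u\cdot p)$ for all good $p\in J^R$ from $u$, and $\bar y\ge\theta+2\sigma$, then $\Test_\theta(x)=1$.
\item[(b)] If $x(p)\le y(u\cdot p)$ for all good $p\in J^R$ from $u$, and $\bar y\le\theta-2\sigma$, then $\Test_\theta(x)=0$.
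\end{enumerate}
\end{lemma}

Lemma~\ref{lem:test} places no condition on the leaves that are not good, although they may be almost all of the leaves.

\begin{lemma}[A good candidate]\label{lem:cand}
Let $v\in K$. In Collect, each search takes polynomial time. The search with $m=n$ finds a solution, and this solution gives a candidate $y$ with
\begin{equation}\label{eq:goodcand}
\sum_\mu y(\mu)\le n,\qquad \sum_{w\in K}y(\mu_w)\ge(1-4\sigma)n.
\end{equation}
\end{lemma}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:collect}]
Fix $v\in K$ and a candidate $y$. By~\eqref{eq:view}, the leaf values in its test satisfy $x(p)=y(\mu_{v\cdot p})$ for every good $p$. Let $y^-$ and $y^+$ be the functions on $V$ that equal $y(\mu_w)$ at $w\in K$, and that equal $0$ and $1$, respectively, outside $K$.

\underline{Step 1}: The candidate in Lemma~\ref{lem:cand} has $\overline{y^-}\ge1-4\sigma$. By Lemma~\ref{lem:test}(a) with $\theta=1-6\sigma$, it is accepted. Hence the candidate that $v$ selects has total weight at most $n$.

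\underline{Step 2}: By Lemma~\ref{lem:test}(b), every accepted candidate has $\overline{y^+}>1-8\sigma$. Since $n-|K|\le\sigma n$, it satisfies
\[
\sum_{w\in K}y(\mu_w)\ge(1-9\sigma)n.
\]

\underline{Step 3}: The strings $\mu_w$, $w\in K$, are distinct. For the selected candidate, Step~2 gives $\sum_{w\in K}(1-y(\mu_w))\le9\sigma n$. Steps~1 and~2 show that all other strings have total weight at most $9\sigma n$. Each omitted string contributes at least $\frac12$ to the first sum, and each extra string in $A_v$ contributes more than $\frac12$ to the second. This gives both bounds.

\underline{Step 4}: A view has $O(d^R)$ vertices, and $d^R\le dN^{\log_2d}$. So $|U|$ and the number of candidates are polynomial in $N$. The searches take polynomial time by Lemma~\ref{lem:cand}. Each test evaluates~\eqref{eq:test} polynomially many times on rationals of polynomial length.
\end{IEEEproof}

An entry for $\id(w)$, with $w\in K$, is missing or wrong only if $\mu_w$ is omitted or an extra string carries the same identifier. Theorem~\ref{thm:collect} therefore implies the following for each $v\in K$:
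\begin{equation}\label{eq:entries}
\begin{gathered}
\text{the entry of $v$ for $\id(w)$ equals $\mu_w$}\\
\text{for all but at most $36\sigma n$ nodes $w\in K$.}
\end{gathered}
\end{equation}
The exceptions in~\eqref{eq:entries} may change from one call of Collect to the next, so the attacker could try to suppress whichever node matters at the moment. The keys prevent this.

\begin{lemma}[Keys give permanent channels]\label{lem:relay}
Let $u,v\in K$. Let $\kappa$ be any table such that, for every clean $p\in J^R$ from $u$, $\kappa(p)$ consists of $\id(u\cdot p)$ and the reverse port sequence. In every call of Relay, $v$ obtains $\beta_u$ when it decodes with $\kappa$.
\end{lemma}

\begin{IEEEproof}
Let $W$ be the set of $w\in K$ for which the entry of $v$ in this call is $(\id(w),Y_w)$. By~\eqref{eq:entries} and Lemma~\ref{lem:core}, $|W|\ge(1-37\sigma)n$.

Suppose $p$ is good from $u$ and $w=u\cdot p$ lies in $W$. Then $\kappa(p)=(\id(w),q)$, where $q$ is a clean walk from $w$ to $u$. By~\eqref{eq:view}, $x(p)=Y_w(q)=\beta_u$.

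If $\beta_u=1$, apply Lemma~\ref{lem:test}(a) at the node $u$, with $\theta=\frac12$ and $y$ the indicator of $W$. If $\beta_u=0$, apply Lemma~\ref{lem:test}(b) with $y$ the indicator of $V\setminus W$. Both applications are valid because $39\sigma\le\frac12$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:known}]
From $G$, every node computes a table as in Lemma~\ref{lem:relay} for each sender $u$. The nodes run Relay once and decode with each table.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
At the start of a phase, let $f=\frac1n|\{w\in K:b_w=1\}|$.

\underline{Step 1}: We relate the tests to $f$. Apply Lemma~\ref{lem:test} with $y(w)=b_w$ on $K$. Outside $K$, take $y=0$ in part (a) and $y=1$ in part (b). For every $v\in K$, this gives
\begin{equation}\label{eq:h}
\begin{aligned}
f\ge\theta+2\sigma&\ \Longrightarrow\ h_v(\theta)=1,\\
f\le\theta-3\sigma&\ \Longrightarrow\ h_v(\theta)=0.
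\end{aligned}
\end{equation}

\underline{Step 2}: We show that a large majority becomes unanimous and stays so. Suppose at least $4n/5$ nodes of $K$ hold the bit $b$ at the start of a phase. Then $f\ge\frac45$ if $b=1$, and $f\le\frac15$ if $b=0$. By~\eqref{eq:h}, all nodes in $K$ lock on $b$ and hold $b$ at the end of the phase. Since $|K|\ge4n/5$, this repeats in every later phase.

If $9n/10$ honest nodes have input $b$, then at least $4n/5$ of them lie in $K$. This proves the second claim of the theorem.

\underline{Step 3}: We show that locked nodes agree with all the bits $\beta_u$, $u\in K$. If some node in $K$ is locked on $1$, then $f>\frac34-3\sigma\ge\frac12+2\sigma$ by~\eqref{eq:h}. So $\beta_u=1$ for all $u\in K$. If some node in $K$ is locked on $0$, then $f<\frac14+2\sigma\le\frac12-3\sigma$. So $\beta_u=0$ for all $u\in K$.

\underline{Step 4}: We find a successful phase. By~\eqref{eq:entries}, after Setup each $v\in K$ stores the true key of at least $|K|-36\sigma n$ nodes of $K$. By double counting, some $u\in K$ has its true key stored by at least
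\[
|K|-36\sigma n\ge(1-37\sigma)n\ge4n/5
\]
nodes of $K$. Consider such a node $v$ in phase $i=\id(u)\le N$. If $v$ is locked, it sets $b_v=\beta_u$ by Step~3. Otherwise, it sets $b_v=\beta_u$ by Lemma~\ref{lem:relay}. At least one phase remains, so by Step~2 all nodes in $K$ output this bit.

\underline{Step 5}: The protocol makes $O(N)$ calls of Exchange and Collect. Each call takes $cR=O(\log N)$ rounds and uses strings of length $O(d^R\log N)=N^{O(1)}$. The complexity bounds follow from Theorem~\ref{thm:collect}.
\end{IEEEproof}

\section{Example}\label{sec:example}

Consider the $6$-regular Ramanujan graphs of~\cite{LPS}, for which $\lambda_2(L)\ge6-2\sqrt5$. These graphs have logarithmic girth. Within a logarithmic radius there is only one route between two nodes, so a report cannot be cross-checked locally. With $\sigma=10^{-3}$, the parameter selection gives $c=102$ and $\varepsilon\approx3\times10^{-10}$. Theorem~\ref{thm:main} applies with this $\varepsilon$ at every size $n$. It also applies, with high probability, to a random regular graph of any fixed degree at least $3$~\cite{Friedman}.

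We have not optimized the constants, and the degree of the polynomial running time is large. The result establishes feasibility, and the protocol as stated is not practical.

\section{Conclusion}\label{sec:conclusion}

On every bounded-degree expander, $\SVA$ achieves almost-everywhere Byzantine agreement against a constant fraction of faulty nodes. It is deterministic, it runs in polynomial time, and it needs no knowledge of the topology. Hence the $n/\log n$ limit of random-walk protocols is not inherent in the problem. We leave open the largest tolerable fraction of faults, and whether linear resilience is compatible with the small polynomial round complexity of~\cite{ADP}.

\appendix
\subsection{Intermediate Results}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:core}]
Choose $w\in V$ and $j\in J$ uniformly at random. The one-step transition matrix is doubly stochastic, so each of the $c+1$ nodes on the walk is uniformly distributed. Hence at most $(c+1)td$ pairs $(w,j)$ give a walk that is not clean.

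Let $S_0$ be the set of nodes with more than $\sigma d/2$ such hops. Then $B\subseteq S_0$ and $|S_0|\le2(c+1)t/\sigma$. If $S_0$ is empty, take $K=V$. Otherwise, start from $S=S_0$. As long as some node outside $S$ has more than $\sigma d/2$ hops that end in $S$, add one such node to $S$.

Suppose $|S|$ reaches $2|S_0|$. At that moment, $|S|\le4(c+1)t/\sigma\le\sigma n/8$ by Assumption~\ref{a:faults}. Half of the nodes in $S$ were added during the process, so
\[
\mathbf 1_S^TP\mathbf 1_S>\sigma|S|/4 .
\]
On the other hand,~\eqref{eq:mix} gives
\[
\mathbf 1_S^TP\mathbf 1_S\le|S|\Big(\frac{|S|}n+\sigma^2\Big)\le\frac{\sigma|S|}4 ,
\]
a contradiction. The process therefore stops with $|S|<2|S_0|$. Let $K=V\setminus S$. A node in $K$ has at most $\sigma d/2$ hops that are not clean and at most $\sigma d/2$ hops that end outside $K$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:test}]
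We prove (a). Define functions $y_k:V\to[0,1]$ by
\[
y_0=y,\qquad y_{k+1}(w)=\psi_\theta\big((Py_k)(w)-\sigma\big).
\]

\underline{Step 1}: We show by induction that $x(p)\ge y_k(u\cdot p)$ for every good $p\in J^{R-k}$. The case $k=0$ is the hypothesis. Let $p\in J^{R-k-1}$ be good, and put $w=u\cdot p\in K$. At most $\sigma d$ hops are not good for $w$, and all values lie in $[0,1]$. Hence
\[
\frac1d\sum_{j\in J}x(pj)\ge\frac1d\sum_{j\text{ good}}y_k(w\cdot j)\ge(Py_k)(w)-\sigma .
\]
Since $\psi_\theta$ is nondecreasing, $x(p)\ge y_{k+1}(w)$.

\underline{Step 2}: Let $e_k=1-y_k$ and $\gamma_k=(\sigma/2)^k$. We show by induction that
\begin{equation}\label{eq:env}
\|e_k\|\le\gamma_k,\qquad \bar y_k\ge\theta+2\sigma .
\end{equation}
Both hold for $k=0$. For every real $a$, we have $1-\psi_\theta(a)\le(\theta+\sigma-a)_+/(2\sigma)$. If~\eqref{eq:env} holds at $k$, then, pointwise,
\[
0\le e_{k+1}\le\frac{(\theta+2\sigma-Py_k)_+}{2\sigma}\le\frac{(\bar y_k-Py_k)_+}{2\sigma}=\frac{(Qe_k)_+}{2\sigma}.
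\]
By~\eqref{eq:mix}, $\|e_{k+1}\|\le(\sigma/2)\|e_k\|\le\gamma_{k+1}$. Also,
\[
\bar y_{k+1}\ge1-\gamma_{k+1}\ge1-\sigma\ge\theta+2\sigma .
\]

\underline{Step 3}: We have $e_R(u)\le\sqrt n\,\gamma_R\le\sigma\sqrt N\,2^{-R}<\frac12$. By Step~1, $x(\emptyset)\ge y_R(u)>\frac12$. This proves (a).

For (b), note that $1-\psi_\theta(a)=\psi_{1-\theta}(1-a)$. Applying the argument above to $1-x$, $1-y$, and $1-\theta$ gives $x(\emptyset)<\frac12$.
\end{IEEEproof}

\subsection{Proof of Lemma~\ref{lem:cand}}

We use the ellipsoid method in the following standard form~\cite[Ch.~3]{GLS}. Let a closed convex subset of $\mathbb R^s$ lie in the ball of radius $r_1$ about the origin, and suppose it has a polynomial-time separation oracle. Given $r_0>0$, the method stops in time polynomial in $s$, $\log r_1$, $\log(1/r_0)$, and the size of the description of the set. It either returns a rational point of the set or reports failure. It does not fail if the set contains a ball of radius $r_0$.

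Let $M=|U|$ and $\zeta=\tau/(8M)$. Node $v$ applies this method to the upper triangle of $X$, with $r_1=M$ and $r_0=\zeta/8$. The linear constraints are checked directly. Exact Gaussian elimination either confirms that $X\succeq0$ or finds a rational vector $a$ with $a^TXa<0$. So each search takes polynomial time.

\begin{IEEEproof}
Call $z\in U_k$ \emph{genuine} if $z=z_k(w)$ for some $w\in K$. This node $w$ is unique, because $\head(z)=\mu_w$. So each $U_k$ has at most $n$ genuine elements. The root $r$ is genuine. By~\eqref{eq:view}, if $z=z_{k+1}(w)$ is genuine and $j$ is good for $w$, then $z[j]=z_k(w\cdot j)$ is a genuine element of $U_k$.

\underline{Step 1}: We show that the search succeeds for $m=n$. Let $\chi\in\{0,1\}^U$ indicate the genuine elements, and put
\[
X^\circ=\tfrac34\chi\chi^T+\zeta(I+\mathbf 1\mathbf 1^T).
\]
Let $X$ be any symmetric matrix within Frobenius distance $\zeta/4$ of $X^\circ$. Then $X\succeq0$ and, for $z\ne z'$,
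\begin{align*}
X_{zz'}-\tfrac34\chi_z\chi_{z'}&\in[\tfrac34\zeta,\tfrac54\zeta],\\
X_{zz}-\tfrac34\chi_z&\in[\tfrac74\zeta,\tfrac94\zeta].
\end{align*}
These bounds give~\eqref{eq:s1}. By Lemma~\ref{lem:core}, the left side of~\eqref{eq:s2} is at least $\frac34(1-\sigma)\chi_z$. This is at least the right side, since $\frac94\zeta\le\tau$. The left side of~\eqref{eq:s3} is at most $\frac34n\chi_z+\frac54M\zeta\le n(X_{zz}+\tau)$. The feasible set therefore contains a ball of radius $\zeta/8$ in the upper-triangle coordinates.

From now on, $X$ is any solution for $m=n$. By~\eqref{eq:s3}, each of its candidates has total weight at most $n$.

\underline{Step 2}: We choose a level at which the genuine mass grows slowly. Write $X_{zz'}=\langle\xi_z,\xi_{z'}\rangle$ for vectors $\xi_z$. Define $F_k(w)=\xi_{z_k(w)}$ if $w\in K$ and $z_k(w)\in U_k$, and $F_k(w)=0$ otherwise. Let
\[
T_k=\sum_{w\in V}\langle F_k(w),F_k(w)\rangle .
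\]
By~\eqref{eq:s1}, $T_R\ge\frac12$ and $T_0\le n$. If $T_k>4T_{k+1}$ held for every $k<R$, then $T_0>4^R/2\ge N^2/2\ge n$, which is impossible.

Take the largest $k<R$ with $T_k\le4T_{k+1}$, and put $T=T_{k+1}$. By maximality, $T\ge T_R\ge\frac12$. Consequently,
\begin{equation}\label{eq:tau}
n\tau\le\sigma/4\le\sigma T/2 .
\end{equation}

\underline{Step 3}: We bound the correlation along hops from below. Let $z=z_{k+1}(w)\in U_{k+1}$ be genuine. At most $\sigma d$ hops are not good for $w$, and each has $X_{z,z[j]}\le X_{zz}$. So~\eqref{eq:s2} gives
\[
\frac1d\sum_{j\text{ good}}\langle F_{k+1}(w),F_k(w\cdot j)\rangle\ge(1-2\sigma)X_{zz}-\tau .
\]
All inner products are nonnegative by~\eqref{eq:s1}, so we may extend the sum to all hops. Summing over $w$ yields
\begin{equation}\label{eq:lower}
\sum_{w\in V}\langle F_{k+1}(w),(PF_k)(w)\rangle\ge(1-2\sigma)T-n\tau ,
\end{equation}
where $P$ acts on each coordinate of $F_k$.

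\underline{Step 4}: We use expansion to pass from hops to all pairs. Let
\[
\Gamma=\sum_{w,w'\in V}\langle F_{k+1}(w),F_k(w')\rangle .
\]
By~\eqref{eq:mix} and the Cauchy--Schwarz inequality, the left side of~\eqref{eq:lower} is at most
\[
\frac\Gamma n+\sigma^2\sqrt{T_kT_{k+1}}\le\frac\Gamma n+2\sigma^2T .
\]
With~\eqref{eq:tau} and $2\sigma^2\le\sigma/2$, this gives $\Gamma\ge(1-3\sigma)nT$.

\underline{Step 5}: We extract one row. The quantity $\Gamma$ is the sum of $X_{zz'}$ over genuine $z\in U_{k+1}$ and genuine $z'\in U_k$. By~\eqref{eq:tau}, the sum of $X_{zz}+\tau$ over genuine $z\in U_{k+1}$ is at most $(1+\sigma/2)T$. Hence some genuine $z\in U_{k+1}$ satisfies
\[
\sum_{z'\in U_k\text{ genuine}}\frac{X_{zz'}}{X_{zz}+\tau}\ge\frac{1-3\sigma}{1+\sigma/2}\,n\ge(1-4\sigma)n .
\]
Each term on the left is at most $1$ by~\eqref{eq:s1}, and the terms have distinct heads $\mu_w$ with $w\in K$. The candidate~\eqref{eq:cand} of this row therefore gives each such $\mu_w$ a weight at least as large as its term. This proves~\eqref{eq:goodcand}.
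\end{IEEEproof}

\end{document}
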